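\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\ph}{\varphi}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\scp}[2]{\langle #1,#2\rangle}

\begin{document}

\title[HOMFLYPT and long virtual knots]{The HOMFLYPT polynomial and the
Goussarov--Polyak--Viro conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chmutov and Polyak found Gauss diagram formulas for the coefficients
$p_{k,l}$ of the HOMFLYPT polynomial of a classical link. We prove that
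their theorem cannot be extended to virtual knots. If $k\geq3$, $l\geq 0$
is even and $k+l\geq9$, then no Gauss diagram formula for $p_{k,l}$, of any
degree, is an invariant of long virtual knots. This disproves the
conjecture of Goussarov, Polyak and Viro that every Vassiliev invariant
extends to a finite type invariant of long virtual knots.
\end{abstract}

\maketitle

\section*{Introduction}

Let $P(L)$ be the HOMFLYPT polynomial \cite{HOM,PT} of an oriented link,
with the conventions
$$aP(L_+)-a^{-1}P(L_-)=zP(L_0),\qquad P(\text{unknot})=1 .$$
Put $a=e^h$ and write $P=\sum p_{k,l}h^kz^l$. Then $p_{k,l}$ is a Vassiliev
invariant of order at most $k+l$ \cite{G}. For knots it vanishes unless $l$
is even and non-negative.

The main theorem of Chmutov and Polyak \cite{CP} expresses each $p_{k,l}$ as
a weighted count of subdiagrams of a Gauss diagram. The count makes sense for
an arbitrary abstract Gauss diagram, but the theorem assumes that the diagram
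comes from a classical link. Its natural strengthening would choose the
weights so that the count is invariant under all Reidemeister moves of
abstract diagrams. This would be a case of the conjecture of Goussarov,
Polyak and Viro \cite[Conjecture 3.C]{GPV} that {\em every finite type
invariant of classical knots extends to a finite type invariant of long
virtual knots}.

The conjecture is known for invariants of order at most $3$ \cite{GPV,IKT}
and for the coefficients $p_{0,l}$ of the Conway polynomial \cite{CKR}.
Goussarov's theorem \cite[Theorem 3.A]{GPV} gives a Gauss diagram formula for
every Vassiliev knot invariant, but only on classical diagrams. Further
explicit formulas for classical links were found by Brandenbursky \cite{Br},
for the first derivative of $P$ at $a=1$, and by Zhang \cite{Zh}, for the
Kauffman polynomial.

We show that the conjecture is false, and that it fails for most HOMFLYPT
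coefficients. {\em If $k\geq3$, $l\geq0$ is even and $k+l\geq9$, then
$p_{k,l}$ is not the restriction of a finite type invariant of long virtual
knots, whatever degree is allowed for the extension} (Theorem~\ref{th:main},
which also treats links). Every simple Lie algebra other than $\fsl_2$ gives
a counterexample of order $9$ as well (Proposition~\ref{pr:lie}). We do not
decide the cases $k=1,2$, the orders from $4$ to $8$, or the case of the Jones
polynomial.

The idea is to get rid of the base point. We find a combination of connected
Jacobi diagrams which behaves like a disconnected one. The Kontsevich integral
turns it into a satellite operation which, to any prescribed degree, forgets
the base point of a virtual companion. An extension of $p_{k,l}$ would then
give a Gauss diagram formula without base point for the Casson invariant, and
torus knots show that there is none.

The algebraic part is modelled on Vogel's calculus of ladders \cite{V}. The
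scalars $t,\omega$ and the cubic polynomial that appear below are his, and
Lemma~\ref{l:comm} is a relative of his relations and of Kneissler's square
tunnelling relation \cite{Kn}. Patureau-Mirand \cite{PM} has already used
Vogel's algebra to find diagrams that are killed by attaching legs. We derive
the ladder identities that we need directly.

In Section~\ref{s:gauss} we define virtual formulas and carry out the torus
knot argument. Section~\ref{s:ladders} sets up the calculus of ladders, and
Section~\ref{s:inv} constructs the special diagram. In Section~\ref{s:patterns}
we realize it by patterns, and in Section~\ref{s:sat} we apply these patterns
to Gauss diagrams. The main theorem is proved in Section~\ref{s:result}.
Section~\ref{s:ex} discusses orders $3$ and $9$.

\section{Gauss diagram formulas and base points}\label{s:gauss}

A {\em Gauss diagram} is an oriented line with finitely many signed arrows,
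whose endpoints are distinct points of the line. A diagram of a long knot gives
a {\em classical} Gauss diagram, with an arrow from the overpass to the
underpass of each crossing. {\em Long virtual knots} are arbitrary Gauss
diagrams modulo the Reidemeister moves $\Omega_1,\Omega_2,\Omega_3$ \cite{GPV}.
The move $\Omega_2$ deletes two arrows of opposite signs with adjacent tails
and adjacent heads. We write $|G|$ for the number of arrows of $G$.

\begin{defn}
A {\em Gauss diagram formula of degree at most $d$} is a function
$$f(G)=\sum_{H\subseteq G}g(H),$$
where $g$ takes values in $\Q$ and vanishes for $|H|>d$. It is a
{\em virtual formula} for a knot invariant $v$ if it is invariant under the
Reidemeister moves and equals $v$ on classical diagrams. For ordered links
with $m$ components we use $m$ based circles in place of the line, and moves
that avoid the base points.
\end{defn}

By inclusion and exclusion,
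\begin{equation}\label{e:mob}
g(H)=\sum_{H'\subseteq H}(-1)^{|H|-|H'|}f(H').
\end{equation}
So a virtual formula for $v$ is the same as an extension of $v$ to a finite
type invariant of long virtual knots in the sense of \cite{GPV}. We put no
bound on $d$ in terms of the order of $v$.

The {\em shift} moves the last endpoint of a Gauss diagram to the front. For
odd $n>0$ let $T_n$ be the standard diagram of the $(2,n)$ torus knot. Its
$2n$ endpoints are alternately tails and heads, the $i$-th is joined to the
$(n+i)$-th, and all signs are positive. Let $U_n$ be the diagram of the unknot
with $n$ identical positive curls in a row. Both diagrams have writhe $n$. The
Casson invariant $v_2=p_{0,2}$ takes the value $(n^2-1)/8$ on $T_n$.

\begin{lem}\label{l:torus}
Let $f$ be a Gauss diagram formula which is invariant under the shift. If
$f(T_n)-f(U_n)=C(n^2-1)/8$ for all odd $n>0$, then $C=0$.
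\end{lem}

\begin{proof}
The value $f(U_n)=\sum_j\binom nj g(U_j)$ is a polynomial in $n$ with constant
term $g(\emptyset)$. By \eqref{e:mob}, $g$ is invariant under the shift. The
double shift preserves $T_n$ and permutes its arrows transitively. Hence
$$f(T_n)=g(\emptyset)+n\sum_H g(H)/|H|,$$
where $H$ runs over the subdiagrams containing the first arrow. Such an $H$ is
given by a subset of $\{2,\dots,n\}$, and its type depends only on the sequence
of parities of the elements. The number of subsets with a given sequence of
parities is a polynomial in $n$ for large odd $n$. Thus $f(T_n)-f(U_n)$ agrees
for large odd $n$ with a polynomial without constant term, and $C=0$.
\end{proof}

That closed virtual knots have no invariant of degree $2$ was observed in
\cite{GPV}. The point of the lemma is that the degree of $f$ is arbitrary. For
the use of twist sequences with virtual knots, compare \cite{Ch}.

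\section{Jacobi diagrams and ladders}\label{s:ladders}

In this section and the next we work with Jacobi diagrams with labelled legs,
over $\Q$, modulo the AS and IHX relations \cite{BN1,CDM}. We write them as
tensor expressions in a Lie algebra with an invariant scalar product. A vertex
is a bracket, and a repeated index of an orthonormal basis $e_i$ is an edge.
Only antisymmetry and the Jacobi identity are used, so {\em all our formulas
are identities of diagrams}. In particular, every diagram $T$ is
{\em invariant}:
$$\sum_jT(x_1,\dots,[c,x_j],\dots,x_s)=0 .$$

Put $E_x=\operatorname{ad}x$ and $E_i=E_{e_i}$. We identify an operator $M$
with the tensor $Me_i\otimes e_i$, so that $\scp M{M'}=\tr(M^TM')$. We write
$x\cdot y=\frac12(x\otimes y+y\otimes x)$. The letters $A$ and $B$ denote
arbitrary symmetric operators, that is, pairs of symmetrized legs. The
three-legged tree is the alternating tensor $\eta(x,y,w)=\scp y{E_xw}$.

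\subsection{Vogel's algebra}
Let $\Lambda$ be the space of those combinations of connected three-legged
diagrams which are alternating in their legs. The result of inserting
$\lambda\in\Lambda$ at a trivalent vertex of a connected diagram does not depend
on the vertex \cite{V}. Indeed, $\lambda(x,y,[u,w])$ is antisymmetric in $x,y$
and in $u,w$, and it satisfies the Bianchi identity by invariance. Like a
curvature tensor, it is therefore symmetric under the exchange of the two pairs,
so $\lambda$ can be moved across an edge.

Thus $\Lambda$ is a commutative algebra, which acts on connected diagrams having
a trivalent vertex. An element has degree $k$ if it adds $2k$ trivalent vertices.

A connected symmetric two-legged diagram commutes with all $E_c$. Placed on one
leg of $\eta$, it therefore gives an element of $\Lambda$. The element given by
the bubble $\kappa=-E_iE_i$ is denoted by $2t$. A few formulas below, such as
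$\kappa=2t$, apply an element of $\Lambda$ to a bare edge. We substitute them only
into connected diagrams, where they hold literally.

\subsection{Ladders}
Let $\Psi$ be the operator that adds a rung between two legs:
$$\Psi(x\otimes y)=E_ix\otimes E_iy=-E_xE_y,\qquad \Psi M=-E_iME_i .$$
It is self-adjoint, and it commutes with transposition and with
$M\mapsto[E_c,M]$. Clearly $\Psi1=2t$. The Jacobi identity gives
$\Psi(x\otimes y-y\otimes x)=-E_{[x,y]}$, that is,
\begin{equation}\label{e:anti}
\Psi M=\tfrac12\scp{E_i}M E_i\quad\text{if }M^T=-M .
\end{equation}
In particular $\Psi E_x=tE_x$. Put $V_x(A)=AE_x+E_xA$. Since
$\scp{E_y}{V_x(A)}=\scp A{-E_xE_y-E_yE_x}$, we have
\begin{equation}\label{e:V}
\scp{E_y}{V_x(A)}=2\scp y{(\Psi A)x},\qquad \Psi V_x(A)=E_{(\Psi A)x}.
\end{equation}

Let $q$ be a polynomial over $\Lambda$ without constant term. The {\em ladder}
$$q[x,y;u,w]=\scp{x\cdot y}{q(\Psi)(u\cdot w)}$$
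is a combination of connected diagrams. It is symmetric in $x,y$, in $u,w$, and
under the exchange of the two pairs. Reading it sideways, we get an operator
$q^\times$ on two-legged tensors:
$$\scp{y\otimes w}{q^\times(x\otimes u)}=q[x,y;u,w].$$
This operator is self-adjoint and commutes with transposition.

\begin{lem}\label{l:U}
The tensor $U(x,y,w)=\scp y{q^\times(E_xA)w}$ satisfies
$$U(x,y,w)+U(y,x,w)=-\tfrac12\scp x{[E_w,q(\Psi)A]y}.$$
\end{lem}

\begin{proof}
We have $U(x,y,w)=q[[x,Ae_i],y;e_i,w]$. Apply the invariance of
$q[x,y;e_i,w]$ with $c=Ae_i$. Since $[e_i,Ae_i]=0$, the left side of the formula
equals $-q[x,y;e_i,[w,Ae_i]]$. The symmetric part of $e_i\otimes E_wAe_i$ is
$\frac12[E_w,A]$.
\end{proof}

For $A=1$ the tensor $U$ is antisymmetric in $x,y$ by the lemma. It is also
antisymmetric in $y,w$, because $q^\times E_x$ is antisymmetric. So we may define
elements $\lambda_q$, $\delta_q$ and $\mu(q)$ of $\Lambda$ by
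\begin{equation}\label{e:mu}
q^\times E_x=\lambda_qE_x,\qquad q^\times1=\delta_q,\qquad
\mu(q)=\delta_q-\lambda_q .
\end{equation}

\begin{lem}\label{l:bianchi}
Let $\ph(\alpha)=\alpha(\alpha+t)(\alpha-2t)$. Then
$\ph^\times A=-\frac12\ph(\Psi)A$.
\end{lem}

\begin{proof}
The claim says that $\ph[x,y;u,w]+\ph[u,y;x,w]+\ph[x,u;y,w]=0$. This sum is
three times the total symmetrization of the ladder, so it suffices to prove that
$\ph[x,x;x,x]=0$. Put $X=E_x$. Since $\Psi(x\otimes x)=-X^2$ and $Xx=0$,
$$\ph[x,x;x,x]=\scp{X^2}{\Psi X^2}-t\tr X^4 .$$
Let $X_j$ be $X$ acting on the $j$-th leg of $\eta$. The sum $X_1+X_2+X_3$ kills
$\eta$ and divides $\sum X_j^4-2\sum_{j<k}X_j^2X_k^2$. Apply the latter to $\eta$
and pair the result with $\eta$. Since
$\scp\eta{(A\otimes B\otimes1)\eta}=\scp A{\Psi B}$, we get
$6t\tr X^4=6\scp{X^2}{\Psi X^2}$.
\end{proof}

\section{An invariant ladder}\label{s:inv}

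Put $Q=-\frac23\ph^\times$ and $\omega=-\frac23\lambda_\ph$, so that
$QE_x=\omega E_x$. In an expression which is linear in $A$ and $B$, we let
$\alpha$ stand for the substitution $A\mapsto\Psi A$ and $\beta$ for
$B\mapsto\Psi B$. For example, $\alpha E_{Ax}=E_{(\Psi A)x}$. All terms in the
three statements of this section are connected diagrams.

\begin{lem}\label{l:five}
$$(\alpha+t)\,QV_x(A)=\bigl(\omega\alpha+t\ph(\alpha)\bigr)V_x(A)
+\alpha\bigl(\omega-\ph(\alpha)\bigr)E_{Ax}.$$
\end{lem}

\begin{proof}
Regard an operator $T_x$ depending linearly on $x$ as the tensor $\scp y{T_xw}$
with legs $x,y,w$, numbered $1,2,3$. Then
$$A_1=E_{Ax},\qquad A_2=AE_x,\qquad A_3=E_xA$$
are obtained by applying $A$ to the corresponding leg of $\eta$. The
transposition $s_{12}$ sends $A_1,A_2,A_3$ to $-A_2,-A_1,-A_3$, and similarly for
$s_{23}$. In particular $A_1+A_2+A_3$ is alternating.

Write $\ph$ for $\ph(\alpha)$, and let $U=\ph^\times(E_xA)$.
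Lemmas~\ref{l:U} and~\ref{l:bianchi} give, respectively,
$$(1+s_{12})U=\tfrac12\ph\,(A_1-A_2),\qquad
(1+s_{23})U=\ph^\times[E_x,A]=\tfrac12\ph\,(A_2-A_3).$$
The tensor $\frac12\ph\,(A_1-A_3)$ satisfies the same two equations, so it differs
from $U$ by an alternating tensor. Modulo alternating tensors we thus have
$$\ph^\times V_x(A)=(1-s_{23})U\equiv\tfrac12\ph\,(2A_1-A_2-A_3)
\equiv\tfrac32\ph A_1 .$$
Hence $\nu=QV_x(A)+\ph A_1$ is alternating.

Let $\Psi_{jk}$ be $\Psi$ acting on legs $j$ and $k$. By \eqref{e:anti} and the
self-adjointness of $Q$, we have $\Psi Q=\omega\Psi$ on antisymmetric tensors. So
\eqref{e:V} gives $\Psi_{23}\nu=(\omega\alpha+t\ph)A_1$. Cyclic permutations of
the legs preserve $\nu$, whence
$$(\Psi_{12}+\Psi_{13}+\Psi_{23})\nu=(\omega\alpha+t\ph)(A_1+A_2+A_3).$$
By invariance, the map $A\mapsto\nu$ commutes with the Casimir operator. This
operator is $2\Psi-4t$ on $A$ and $2(\Psi_{12}+\Psi_{13}+\Psi_{23})-6t$ on $\nu$.
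Therefore the left side of the last formula is $(\alpha+t)\nu$. It remains to
subtract $(\alpha+t)\ph A_1$ from both sides.
\end{proof}

Now put
\begin{align*}
R(\alpha,\beta)&=(\beta+t)\bigl(\ph(\alpha)-\omega\bigr)
 -(\alpha+t)\bigl(\ph(\beta)-\omega\bigr)\\
&=(\alpha-\beta)\bigl(\omega+(\alpha+t)(\beta+t)(\alpha+\beta-2t)\bigr).
\end{align*}

\begin{lem}\label{l:comm}
$\alpha\beta R(\alpha,\beta)\,[A,B]=0$.
\end{lem}

\begin{proof}
Put $\Gamma(x,y)=\scp{V_x(A)}{V_y(B)}$ and $S(x,y)=\scp x{ABy}$. By \eqref{e:V},
$$\scp{E_{Ax}}{V_y(B)}=2\beta S,\qquad \scp{V_x(A)}{E_{By}}=2\alpha S .$$
Multiply the equality $\scp{QV_x(A)}{V_y(B)}=\scp{V_x(A)}{QV_y(B)}$ by
$(\alpha+t)(\beta+t)$, and apply Lemma~\ref{l:five} on each side:
\begin{multline*}
(\beta+t)\Bigl(\bigl(\omega\alpha+t\ph(\alpha)\bigr)\Gamma
 +2\alpha\beta\bigl(\omega-\ph(\alpha)\bigr)S\Bigr)\\
=(\alpha+t)\Bigl(\bigl(\omega\beta+t\ph(\beta)\bigr)\Gamma
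 +2\alpha\beta\bigl(\omega-\ph(\beta)\bigr)S\Bigr).
\end{multline*}
This simplifies to $tR\,\Gamma=2\alpha\beta R\,S$. Now antisymmetrize in $x$ and
$y$. Expanding the traces, we find
$$\Gamma(x,y)-\Gamma(y,x)=\tr\bigl([E_{[x,y]},A]B\bigr).$$
This is killed by $\alpha-\beta$, because $\Psi$ is self-adjoint and commutes with
$[E_c,\,\cdot\,]$. So it is killed by $R$. Finally,
$S(x,y)-S(y,x)=\scp x{[A,B]y}$.
\end{proof}

Using \eqref{e:mu}, define $\mu_1=\mu\bigl(\beta^2(\beta+t)\bigr)$,
$\mu_2=\mu\bigl(\beta^2(\ph(\beta)-\omega)\bigr)$, and
\begin{equation}\label{e:F}
F(\alpha)=\alpha\Bigl(\mu_1\bigl(\ph(\alpha)-\omega\bigr)-\mu_2(\alpha+t)\Bigr).
\end{equation}
The elements $t,\omega,\mu_1,\mu_2$ have degrees $1,3,3,5$. So $F$ is homogeneous
of degree $7$ if $\alpha$ has degree $1$.

\begin{prop}\label{pr:inv}
$[E_c,F(\Psi)A]=0$.
\end{prop}

\begin{proof}
For any operator $M$, the definition of $q^\times$ gives
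$q(\Psi)(u\cdot e_i)Me_i=q^\times(M)u$. Therefore
$$[A,q(\Psi)(u\cdot e_i)]\,Me_i=\Theta_q(A,M)u,\quad\text{where}\quad
\Theta_q(A,M)=A\,q^\times(M)-q^\times(AM).$$
Write $\alpha\beta^2R(\alpha,\beta)=\sum_j r_j(\alpha)q_j(\beta)$. By
Lemma~\ref{l:comm}, multiplied by $\beta$,
\begin{equation}\label{e:theta}
\sum_j\Theta_{q_j}\bigl(r_j(\Psi)A,M\bigr)=0\qquad\text{for all $A$ and $M$.}
\end{equation}
On the other hand, \eqref{e:mu} gives
\begin{align*}
\Theta_q([E_c,A],1)&=\delta_q[E_c,A]-q^\times[E_c,A],\\
\Theta_q(A,E_c)+\Theta_q(A,E_c)^T&=-\lambda_q[E_c,A]+q^\times[E_c,A].
\end{align*}
These add up to $\mu(q)[E_c,A]$. So three instances of \eqref{e:theta} add up to
$\sum_j\mu(q_j)[E_c,r_j(\Psi)A]=0$, and $\sum_j\mu(q_j)r_j=F$.
\end{proof}

\begin{defn}
Let $\sE$ be the ladder $F[x,y;u,w]$. Let $w_2$ be the bubble $\kappa$ with both
legs on an oriented line, and put $\sD=F(2t)\,w_2$.
\end{defn}

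The ladder $\sE$ has $14$ trivalent vertices and $4$ legs, so its degree as a
Jacobi diagram is $9$. Although it is connected, Proposition~\ref{pr:inv} says
that it is invariant in each of its two pairs of legs {\em separately}. Since
$\Psi\kappa=2t\kappa$, joining $u$ to $w$ through a bubble and placing $x,y$ on
the line turns $\sE$ into $\sD$. The degree of $\sD$ is also $9$.

\section{Patterns and the Kontsevich integral}\label{s:patterns}

Mark $r=1$ or $r=2$ points in a disc $\mathbb D$. An {\em $r$-pattern} is a string
link in $\mathbb D\times[0,1]$ which consists of the vertical segments over these
points, called {\em poles}, and one more strand, called the {\em string}. The ends
of the string lie over a base point near $\partial\mathbb D$. Patterns are taken up
to isotopy fixing the poles. We pull the two ends of the string to the side of the
cylinder, and draw the string as a long knot diagram in the punctured disc.

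A double point of a {\em singular} pattern is either a self-intersection of the
string or an intersection of the string with a pole. As usual, a singular pattern
stands for the alternating sum of its resolutions. Let $\cF_n$ be the span of the
singular patterns with $n$ double points.

Let $\cA$ be the algebra of Jacobi diagrams on the $r+1$ strands modulo STU, and
let $\bar\cA$ be its quotient by diagrams with an isolated chord. We use the
Kontsevich integral $Z$ of parenthesized string links, with values in the completion
of $\bar\cA$ \cite{LM,CDM}. It has the following standard properties.
\begin{itemize}
\item[(Z1)] It is an isotopy invariant and is multiplicative under stacking. Adding
a distant trivial strand, outside all parentheses, adds a bare strand to $Z$.
\item[(Z2)] The integral of a singular string link is its chord diagram plus terms
of higher degree.
\item[(Z3)] For a singular $1$-pattern with $s$ self-intersections of the string, $Z$
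is a series of chord diagrams which have no chord with both ends on the pole, and at
least $s$ chords with both ends on the string.
\end{itemize}
Property (Z3) holds because chords are horizontal, the pole is vertical, and every
double point contributes a chord to every term.

The next lemma is a version of Kontsevich's theorem for a handlebody. Closely related
statements are in \cite{HM,BDHLS}. We include a proof, which adapts that of
\cite[Theorem 6]{BN1}.

\begin{lem}\label{l:univ}
If $\xi$ is a linear combination of $r$-patterns and $Z(\xi)$ vanishes in degrees
less than $n$, then $\xi\in\cF_n$.
\end{lem}

\begin{proof}
Call a Jacobi diagram {\em admissible} if each of its components has a leg on the
string. Let $\cC$ be the span of admissible chord diagrams, modulo the 4T relations in
which at least two of the three arcs lie on the string. Two singular patterns with the
same chord diagram differ by crossing changes. So, as for knots, there is a surjection
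from the degree $k$ part of $\cC$ onto $\cF_k/\cF_{k+1}$, and it kills diagrams with an
isolated chord. By (Z2) and induction on $k$, it suffices to prove that an element of
$\cC$ which vanishes in $\bar\cA$ is a combination of diagrams with an isolated chord.

We first show that $\cC\to\cA$ is injective. Let $J$ be admissible. Choose one outgoing
edge at each trivalent vertex, in such a way that following outgoing edges always leads
to the string. Resolve $J$ by STU along these edges. Each tree of outgoing edges becomes
an iterated commutator of chord ends on the string, and we get an element
$\rho(J)\in\cC$.

This element does not depend on the choice. Indeed, one can pass from one choice to
another by changing one vertex at a time, in order of distance from the string in the
second choice. A single change moves the commutator with an element $y$ from one end of a
chord to the other, where $y$ is what hangs on the third edge of the vertex. Both ends of
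this chord are on the string. If $y$ is a chord end, the change is a 4T relation of $\cC$.
For an iterated commutator $y$ it follows by the Jacobi identity.

The map $\rho$ clearly respects AS. For IHX, choose the outgoing edges in the graph with
the middle edge contracted; the relation becomes the Jacobi identity. The map also
respects every STU relation whose three terms are admissible. On the string, take the leg
of the new vertex as its outgoing edge. On a pole, make a choice for the two terms without
the new vertex, and direct the new vertex along one of its edges that do not go to the
pole. The relation becomes a sum of 4T relations of $\cC$.

By the Poincar\'e--Birkhoff--Witt theorem for diagrams \cite{BN2}, averaging over the
orders of the legs is an isomorphism $\chi$ from the space of open Jacobi diagrams, with
legs coloured by the strands, onto $\cA$. The admissible open diagrams span a direct
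summand $\mathcal B$ of that space. The map $\rho\chi:\mathcal B\to\cC$ is well defined.
It is onto by induction on the number of legs, because reordering the legs of an
admissible diagram changes it by admissible diagrams with fewer legs. Its composition with
$\cC\to\cA$ is the injective map $\chi|_{\mathcal B}$. Hence $\cC\to\cA$ is injective.

Finally, let $\psi$ be the deframing operator on $\cA$. It replaces each chord with both
ends on one strand by that chord minus an isolated chord on the same strand, and it kills
diagrams with an isolated chord. If $C\in\cC$ vanishes in $\bar\cA$, then $\psi(C)=0$ in
$\cA$, and hence in $\cC$. But $C-\psi(C)$ is a combination of admissible diagrams with an
isolated chord.
\end{proof}

Given a $1$-pattern $\pi$, add a distant first pole to get a $2$-pattern $\pi'$. Let $\pi''$
be the image of $\pi'$ under the Dehn twist of $\mathbb D$ along a curve which encloses both
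marked points but not the base point. As a string link, $\pi''$ is conjugate to $\pi'$ by a
pure braid, namely the full twist of the two poles.

Fix $j\geq0$ and a Jacobi diagram $Y$ on the string, and put $n=9+j+\deg Y$. Place the legs
$x,y$ of $t^j\sE$ on the string and the legs $u,w$ on the pole, and multiply by $Y$. Denote
the result by $\sE_{j,Y}$. Resolving it by STU on the string gives a combination of chord
diagrams with $n-2$ chords on the string and two chords from the string to the pole. Let
$\tau_0$ be a corresponding combination of singular $1$-patterns.

\begin{lem}\label{l:tau}
For every $d$ there is a combination of $1$-patterns $\tau=\tau_0+\tau_1$ such that
$\tau'-\tau''\in\cF_{2d+1}$. Here $\tau_1$ is a combination of singular patterns, each with
more than $n$ double points, of which at least $n-2$ are self-intersections of the string.
\end{lem}

\begin{proof}
By (Z2) and (Z3), $Z(\tau_0)-\sE_{j,Y}$ is a series of admissible chord diagrams of degree
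greater than $n$, each having at least $n-2$ chords on the string. Realize its lowest terms
by singular patterns and subtract them from $\tau_0$. The new error has the same form and
higher degree. After finitely many steps we get $\tau$ with $Z(\tau)=\sE_{j,Y}$ in degrees at
most $2d$.

In these degrees $Z(\tau')$ is $\sE_{j,Y}$ with a bare first pole added. By STU and
Proposition~\ref{pr:inv}, the end of any chord can be moved past either pair of legs of $\sE$.
By invariance it can also be moved past $Y$. So $\sE_{j,Y}$ is central in the algebra of
diagrams on three strands. Since $\tau''$ is conjugate to $\tau'$ by a pure braid, (Z1) gives
$Z(\tau'')=Z(\tau')$ in degrees at most $2d$. Now apply Lemma~\ref{l:univ}.
\end{proof}

\section{Satellites of Gauss diagrams}\label{s:sat}

Join the marked points to $\partial\mathbb D$ by disjoint co-oriented arcs, called {\em cuts}.
Let $G$ be a Gauss diagram on $r$ oriented intervals. Open the disc along the cuts, and insert
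bands which follow the intervals of $G$ and cross each other as its arrows prescribe. A diagram
of an $r$-pattern $\pi$ then becomes a Gauss diagram $\pi(G)$ on a line, the {\em satellite}.

Explicitly, call an intersection of the string with the $i$-th cut a {\em passage} through the
$i$-th band. The satellite has an arrow for each crossing of $\pi$. An arrow of $G$ from the
$i$-th interval to the $k$-th gives one more arrow for each pair of passages through these two
bands. The sign of this arrow is the original sign times the directions of the two passages.

The bands define an embedding of the complement of a neighbourhood of the poles into a thickened
surface, and $\pi(G)$ is the Gauss diagram of the image of the string. So the long virtual knot
$\pi(G)$ depends only on the isotopy class of $\pi$. A move $\Omega_2$ on $G$ changes $\pi(G)$ by
several such moves. If $r=1$ and $G$ is classical, then $\pi(G)$ is the usual satellite with the
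blackboard framing.

In the next two lemmas, $f$ is a Gauss diagram formula of degree at most $d$ which is invariant
under the Reidemeister moves. We extend $f(\pi(G))$ linearly in $\pi$.

\begin{lem}\label{l:local}
The function $G\mapsto f(\pi(G))$ is a Gauss diagram formula of degree at most $d$. If
$\xi\in\cF_{2d+1}$, then $f(\xi(G))=0$ for all $G$.
\end{lem}

\begin{proof}
A subdiagram of $\pi(G)$ with at most $d$ arrows involves at most $d$ arrows of $G$. This proves
the first claim.

The resolutions of a singular pattern with $2d+1$ double points differ by independent
modifications of $2d+1$ disjoint short arcs of the string. Each arrow of the satellite comes from
two points of the string, which are the branches of a crossing or two passages. A subdiagram with
at most $d$ arrows thus comes from at most $2d$ points, and its type is determined by the string
near these points. At least one of the short arcs contains none of them. Changing the resolution
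on the first such arc pairs off the contributions of subdiagrams to the alternating sum, with
opposite signs.
\end{proof}

\begin{lem}\label{l:shift}
If $\tau$ is a combination of $1$-patterns with $\tau'-\tau''\in\cF_{2d+1}$, then
$G\mapsto f(\tau(G))$ is invariant under the shift.
\end{lem}

\begin{proof}
We may draw the patterns in $\tau'$ in a thin annulus along a simple based loop $x_2$ which
crosses only the second cut. The Dehn twist takes this loop to a simple loop $\gamma$. With
suitable choices of the direction of the twist and of the co-orientation of the first cut, $\gamma$
crosses the cuts according to the word $x_1x_2x_1^{-1}$. The patterns in $\tau''$ lie in a thin
annulus along $\gamma$.

Let $\widehat G$ be a Gauss diagram on two intervals, and let $G$ be obtained from it by deleting
the first interval and all arrows that touch it. Then $\tau'(\widehat G)=\tau(G)$ and
$\tau''(\widehat G)=\tau(\gamma(\widehat G))$ as combinations of long virtual knots. By
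Lemma~\ref{l:local},
\begin{equation}\label{e:ad}
f(\tau(G))=f\bigl(\tau(\gamma(\widehat G))\bigr).
\end{equation}

Now start from any nonempty $G$. Let $o$ be its last endpoint, let $e$ be the arrow containing $o$,
and let $o'$ be the other end of $e$. Form $\widehat G$ by adding a first interval and one arrow.
This arrow joins the first interval to a point next to $o'$, and it has the same sign and direction
as $e$.

In $\gamma(\widehat G)$ the new arrow is replaced by two arrows. The arrow $e_+$ has an end at the
very beginning of the line and has the sign of $e$. The arrow $e_-$ has an end at the very end of the
line and has the opposite sign. Their other ends are adjacent and lie next to $o'$, in an order which
does not depend on the side of $o'$ that we used. Choose the side so that the end of $e_-$ is adjacent
to $o'$. Then $e$ and $e_-$ cancel by $\Omega_2$, and what remains is the shift of $G$. So
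\eqref{e:ad} is the required equality.
\end{proof}

\section{HOMFLYPT coefficients without virtual formulas}\label{s:result}

\begin{thm}\label{th:obs}
Let $v$ be a rational Vassiliev knot invariant of order at most $n$, with weight system $W_v$ in
degree $n$. If $v$ has a virtual formula, then
$$W_v\bigl((t^j\sD)\,Y\bigr)=0$$
for every $j\geq0$ and every Jacobi diagram $Y$ on the line of degree $n-9-j$.
\end{thm}

\begin{proof}
Let $f$ be a virtual formula for $v$, of degree at most $d$, and take $\tau$ from Lemma~\ref{l:tau}.
By Lemmas~\ref{l:local} and~\ref{l:shift}, $f_\tau(G)=f(\tau(G))$ is a Gauss diagram formula which is
invariant under the shift. On classical diagrams it is the invariant $v(\tau(K))$ of the framed knot
$K$. We now compute this invariant.

A crossing change in $K$ is a sequence of crossing changes in the satellite. Every term of $\tau$ has
at least $n-2$ self-intersections of the string. Hence $v(\tau(K))$ is an invariant of framed knots of
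order at most $2$, and only the terms with exactly $n-2$ self-intersections contribute to its weight
system $W$ in degree $2$.

The contribution of such a term is given by the usual cabling rule. Resolve the double points on the
pole. Lift the legs of the diagram on the companion to the passages through the band in all possible
ways, with signs given by the directions of the passages. Then apply $W_v$. This rule respects STU, so
it applies to the diagram $w_2$.

The two resolutions of a double point on the pole differ by one passage, located at that point of the
string. In the alternating sum over the resolutions, only the lifts with a leg on each of these passages
survive. But $w_2$ has just two legs. The relevant terms of $\tau_1$ have at least three double points on
the pole, so they contribute nothing. For $\tau_0$ there are two lifts, and each of them joins the two
legs of $\sE_{j,Y}$ on the pole through a bubble. Therefore
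$$W(w_2)=\pm2\,W_v\bigl((t^j\sD)\,Y\bigr).$$

For a fixed framing, $v(\tau(K))$ is an invariant of unframed knots of order at most $2$. So it equals
$Cv_2(K)$ plus a constant. Here $C$ is the value of $W$ on the deframing of the diagram with two crossing
chords, which is $\pm\frac12w_2$. Thus $C=\pm W_v((t^j\sD)Y)$, whatever the framing. In particular
$f_\tau(T_s)-f_\tau(U_s)=C(s^2-1)/8$ for all odd $s>0$. By Lemma~\ref{l:torus}, $C=0$.
\end{proof}

To apply the theorem we evaluate $\sD$ in a simple Lie algebra $\g$. Take the compact form, and normalize
the scalar product so that long roots have square length $2$. Then $\Lambda$ acts by scalars, and $t$ is
the dual Coxeter number. On a summand of $S^2\g$ with Casimir eigenvalue $c\geq0$, the operator $\Psi$ acts
by $2t-c/2$. Taking traces over $S^2\g$ and using \eqref{e:mu}, we get
$$\tr q(\Psi)=\tr(q^\times1)=\delta_q\dim\g,\qquad
\tr\Psi q(\Psi)=\scp{E_i}{q^\times E_i}=2t\lambda_q\dim\g .$$
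Hence
\begin{equation}\label{e:mu1}
\mu_1=\frac{\tr\bigl((2t-\Psi)\Psi^2(\Psi+t)\bigr)}{2t\dim\g}.
\end{equation}
By Proposition~\ref{pr:inv}, the image of $F(\Psi)$ in $S^2\g$ consists of invariants. So $F$ vanishes at the
eigenvalue of $\Psi$ on every nontrivial irreducible summand.

\begin{lem}\label{l:sl}
For $\fsl_N$ with $N\geq4$ we have $F(2t)=24N^3(N^2-1)(N^2-4)$.
\end{lem}

\begin{proof}
Here $t=N$. The nontrivial irreducible summands of $S^2\fsl_N$ are as follows.
$$\begin{array}{c||c|c|c}
\text{dimension}&\frac14N^2(N-1)(N+3)&\frac14N^2(N+1)(N-3)&N^2-1\\[2pt]\hline
\text{eigenvalue of }\Psi&-2&2&N
\end{array}$$
The trace in \eqref{e:mu1} equals
$$2N^2(N^2-1)\bigl((N+3)(N-2)+(N-3)(N+2)+N^2\bigr)=6N^2(N^2-1)(N^2-4).$$
So $\mu_1=3N(N^2-4)$. By \eqref{e:F}, $F$ is a quartic with leading coefficient $\mu_1$, and it vanishes at
$0,-2,2,N$. Thus $F(2N)=\mu_1\cdot2N(2N+2)(2N-2)N$.
\end{proof}

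\begin{thm}\label{th:main}
Let $k\geq3$, let $l\geq0$ be even, and suppose that $k+l\geq9$. Then the knot invariant $p_{k,l}$ has no
virtual formula. In particular, Conjecture 3.C of \cite{GPV} is false.

More generally, for ordered links with $m$ components, $p_{k,l}$ has no virtual formula if $k\geq m+2$, the
number $l+m-1$ is even and non-negative, and $k+l\geq9$.
\end{thm}

\begin{proof}
Put $n=k+l$. The substitution $a=e^{N\hbar/2}$, $z=e^{\hbar/2}-e^{-\hbar/2}$ turns $P$ into the quantum invariant
of $\fsl_N$ in the standard representation \cite{BN1,CDM}. Let $J$ be a product of connected diagrams of degrees
at least $2$, of total degree $n$. Comparing the terms of order $n$ gives
\begin{equation}\label{e:ws}
\sum_{k'+l'=n}W_{p_{k',l'}}(J)\,(N/2)^{k'}=\pm W_N(J),
\end{equation}
where $W_N(J)$ is the scalar by which $J$ acts in that representation, and the sign does not depend on $N$.

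Choose $j\in\{0,1\}$ and $i\geq0$ with $n=9+j+2i$, and take $J=(t^j\sD)\,w_2^i$. Since $W_N(w_2)=\pm2(N^2-1)$,
Lemma~\ref{l:sl} gives
$$W_N(J)=\pm\,24\cdot2^{i+1}N^{3+j}(N^2-1)^{i+2}(N^2-4)$$
for $N\geq4$. So \eqref{e:ws} is an identity of polynomials in $N$. The coefficients of $(N^2-1)^{i+2}(N^2-4)$, as
a polynomial in $N^2$, are all nonzero, since its roots are positive. Hence $N^{k'}$ occurs in $W_N(J)$ whenever
$3+j\leq k'\leq n$ and $k'\equiv n\pmod2$. The number $k$ satisfies these conditions, because $l$ is even and
$k\geq3$. Thus $W_{p_{k,l}}(J)\neq0$, and Theorem~\ref{th:obs} applies.

For links, restrict a virtual formula to diagrams with no arrows on the last $m-1$ circles. Adding $m-1$ split
unknots to a knot multiplies $P$ by $\bigl((e^h-e^{-h})/z\bigr)^{m-1}$. So we would get a virtual formula for the
knot invariant $2^{m-1}p_{k-m+1,\,l+m-1}$ plus an invariant of lower order. Its weight system does not vanish on
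$J$, which again contradicts Theorem~\ref{th:obs}.
\end{proof}

\section{Low degree examples}\label{s:ex}

\begin{ex}
The particular formulas of \cite{CP} fail to be virtual formulas already in order $3$. Write $\mathsf o_i$ and
$\mathsf u_i$ for the tail and the head of the $i$-th arrow, and let all signs be positive. The diagrams
$$G_1=\mathsf u_1\mathsf u_3\mathsf o_4\mathsf o_2\mathsf o_1\mathsf u_4\mathsf u_2\mathsf o_3,\qquad
G_2=\mathsf u_3\mathsf u_1\mathsf o_4\mathsf o_1\mathsf o_2\mathsf u_4\mathsf o_3\mathsf u_2$$
differ by $\Omega_3$. With $x=a^{-2}$ and $y=a^{-1}z$, the state sum of \cite{CP} gives
$$P(G_1)=x+x^2-x^3+(1+x)y^2,\qquad P(G_2)=(2x-x^2)^2+(1+2x-x^2)y^2 .$$
The coefficients of $hz^2$ are $-6$ and $-4$. (A closing remark in the preprint version of \cite{CKR} attributes to
\cite{CP} an extension of $P$ to virtual string links. The revised text of \cite{CP} makes no such claim.) In order
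$3$ the defect can be repaired by choosing other weights \cite{GPV,IKT}. Theorem~\ref{th:main} shows that from order
$9$ on it cannot be repaired when $k\geq3$.
\end{ex}

\begin{ex}
In order $9$ we have $W_N(\sD)=\pm48\,(N^9-6N^7+9N^5-4N^3)$. So the first counterexamples given by
Theorem~\ref{th:main} are $p_{3,6}$, $p_{5,4}$, $p_{7,2}$ and $p_{9,0}$.
\end{ex}

Order $9$ suffices for other Lie algebras as well.

\begin{prop}\label{pr:lie}
Let $\g\neq\fsl_2$ be a simple Lie algebra, and let $V$ be a nontrivial irreducible representation. Then the
coefficient of $\hbar^9$ in the quantum invariant of zero-framed knots associated with $(\g,V)$ has no virtual
formula.
\end{prop}

\begin{proof}
The weight of $\sD$ is a nonzero multiple of $F(2t)\cdot2t\cdot c_V$, where $c_V\neq0$ is the Casimir eigenvalue of
$V$. So by Theorem~\ref{th:obs} it suffices to prove that $F(2t)\neq0$.

The eigenvalues of $\Psi$ on $S^2\g$ lie in $[-2,2t]$, and $-2$ is attained on the summand whose highest weight is
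twice the highest root. Since $t>2$, formula \eqref{e:mu1} gives $\mu_1>0$. By Lemma~\ref{l:bianchi},
$$\tr\ph(\Psi)=\tr(\ph^\times1)=-\tfrac12\ph(2t)\dim\g=0 .$$
As $\ph(-2)>0$, some eigenvalue $b$ has $\ph(b)<0$, which forces $0<b<2t$. The cubic $F(\alpha)/\alpha$ vanishes at
$-2$ and $b$, and by \eqref{e:F} its roots add up to $t$. Its third root $t+2-b$ is therefore also less than $2t$.
Hence $F(2t)>0$.
\end{proof}

\begin{rem}
The polynomial $W_N(\sD)$ vanishes exactly for $N=0,\pm1,\pm2$. At $N=0$ one has the Conway polynomial, whose
coefficients do extend \cite{CKR}, and at $N=\pm1$ the invariant is trivial. The values $N=\pm2$ give the Jones
polynomial, about which our obstruction says nothing. For knots, the HOMFLYPT coefficients that remain undecided are
those of order at least $4$ with $k=1$ or $k=2$, and the finitely many with $k\geq3$ and $4\leq k+l\leq8$. We do not
know whether $9$ is the least order of a counterexample.
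\end{rem}

\end{document}
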